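\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\prop}[1]{\medskip\noindent\textbf{#1}.}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\on}[1]{\|#1\|_{\circ}}
\newcommand{\all}[1]{\|#1\|_{*}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Elliptic Riesz transforms of $s$-dimensional measures]
{An elliptic $s$-Riesz transform of an $s$-dimensional measure can be bounded,
and Vitushkin's conjecture fails in order four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Box$ be the wave operator in $\R^d$, $d\ge9$. We prove that, for all large $T$,
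there is a compact purely $(d-3)$-unrectifiable set of finite positive
$\HH^{d-3}$-measure that is not removable for Lipschitz solutions of the elliptic
equation $\Delta^2u+T^2\Box^2u=0$. By the theorems of David--Mattila and
Nazarov--Tolsa--Volberg, there is no such example among real homogeneous operators
of second order. More generally, for every real $s\ge6$ we find a kernel $G$, homogeneous of degree
$1-s$ and with smooth positive Fourier transform, and a totally lower irregular
$s$-dimensional measure $\mu$ such that $\nabla G*\mu$ is bounded.
Thus the Eiderman--Nazarov--Volberg theorem does not extend to elliptic kernels of higher codimension.
\end{abstract}
\maketitle

\section{Introduction}\label{introd}

Let $1<s<d$. We call $K=\nabla G$ an \emph{elliptic $s$-Riesz kernel} in $\R^d$ if $G$ is
homogeneous of degree $1-s$ and $\widehat G$ is even, smooth and strictly positive
away from the origin. The usual Riesz kernel $x/|x|^{s+1}$ corresponds, up to a constant factor, to
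$\widehat G(\xi)=|\xi|^{s-1-d}$. Other examples come from the fundamental solutions of real
homogeneous elliptic operators $L$ of order $d-s+1$. For these, $K*\mu$ is bounded exactly
when $G*\mu$ is a Lipschitz function. A compact set $E$ is \emph{removable} if every Lipschitz function that solves
$Lu=0$ off $E$ solves it on $E$ as well.

Following \cite{ENV}, we say that a nonzero finite positive measure $\mu$ is
\emph{$s$-dimensional} if $\HH^s(\supp\mu)<+\infty$, and \emph{totally lower irregular} if
$\liminf_{r\to0+}r^{-s}\mu(B(x,r))=0$ for $\mu$-a.e.\ $x$. Our purpose is to show that such a measure can
have a bounded elliptic Riesz transform.

Write $x=(x',x_d)\in\R^{d-1}\times\R$, and put $H(x)=|x'|^2-x_d^2$ and $\Box=H(\partial)$.

\begin{theorem}
Let $d\ge9$ and $d-3\le s<d-2$. Put $\gamma=\frac{d+1-s}2\in(\frac32,2]$ and define an elliptic $s$-Riesz kernel
$K=\nabla G$ by
\begin{equation}\label{symbol}
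\widehat G(\xi)=T^{\gamma-1}|\xi|^{-2}\re\,\bigl(|\xi|^2+iTH(\xi)\bigr)^{1-\gamma}.
\end{equation}
If $T$ is large enough, then there is a probability measure $\mu$ with compact support $E$ such that
$$
0<\HH^s(E)<+\infty,\qquad \|K*\mu\|_{L^\infty(\R^d)}<+\infty,
$$
and both $\mu$ and $\HH^s|_E$ have lower $s$-density zero at every point.
\end{theorem}

For $s=d-3$, formula \eqref{symbol} reads $\widehat G=T/(|\xi|^4+T^2H(\xi)^2)$. Hence $u=G*\mu$ is a Lipschitz
function with $(\Delta^2+T^2\Box^2)u=T\mu$. A rectifiable set of finite measure has positive density at almost all of its points
\cite{Ma}, so $E$ is purely unrectifiable. We arrive at the following statement.

\begin{corollary}
For every $d\ge9$ and all large $T$, there is a compact purely $(d-3)$-unrectifiable set $E\subset\R^d$ with
$0<\HH^{d-3}(E)<+\infty$ that is not removable for Lipschitz solutions of
$$
\Delta^2u+T^2\Box^2u=0\,.
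$$
\end{corollary}

The dimension $d-3$ is the critical one here, since sets of zero $\HH^{d-3}$-measure are removable
\cite{HP}. The order four is the least possible. Indeed, a real homogeneous elliptic operator
has even order, and in order two it is $\pm\Delta$ in suitable linear coordinates. For $\Delta$, every
purely unrectifiable compact set of finite $\HH^{d-1}$-measure is removable. This analog of Vitushkin's conjecture
was proved by David and Mattila \cite{DM} in the plane, and by Nazarov, Tolsa and Volberg \cite{NTV} in all dimensions.

Let us recall what has been published about the usual Riesz kernel with non-integer $s$. The transform of an
$s$-dimensional measure is unbounded if $s<1$ (Prat \cite{P}), if the lower density is positive
(Vihtil\"a \cite{Vi}), and if $d-1<s<d$ (Eiderman, Nazarov and Volberg \cite{ENV}). In the last range, Jaye,
Nazarov, Reguera and Tolsa \cite{JNRT} obtained the sharp quantitative form of this result, conjectured in \cite{MPV}.
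For integer $s$ and Ahlfors regular measures, a solution of the David--Semmes problem in all remaining codimensions
has recently been announced in \cite{O}.

The proof in \cite{ENV} draws on ellipticity, on antisymmetry, and on a maximum principle. Its authors ask
whether, in higher codimension, the maximum principle can be proved in some weak form or bypassed; see also \cite{EN}.
Our theorem shows that ellipticity, antisymmetry and positivity of the energy are not enough for either purpose. It does \emph{not} decide the question for the
rotation invariant kernel itself.

Odd kernels that are bounded on purely unrectifiable sets were found by Huovinen \cite{H}, Jaye and Nazarov
\cite{JN}, and Mateu and Prat \cite{MP}. None of those kernels is the full gradient of an elliptic potential. The examples in
\cite{JN} and \cite{MP} rest on the fact that the transform of a ball vanishes inside that ball. From them we borrow the idea of
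repeatedly replacing mass by tiny blocks whose transform is small on their own support. For an elliptic Riesz kernel, no compactly supported
block has zero transform on its support (see \eqref{virial} below), so both the blocks and the way of assembling them have to be different.
A precedent of another kind is the example of Maz'ya and S.~Nazarov \cite{MN}, in which the vertex of a cone is an irregular boundary
point for a fourth order elliptic equation in high dimension.

\section{Definitions and notation}\label{defnot}

We keep $d$ and $s$ as in the theorem and write $R\nu=K*\nu$. Complex powers always have their principal values.
Until the end of Section \ref{tower}, the constants $C,c>0$ depend only on $d$ and $s$. After that $T$ is fixed,
and they may depend on $T$ too. Constants with indices keep their values throughout.

A compactly supported finite positive measure $\nu$ is called \emph{diffuse} if
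$\sup_{x,r}r^{2-d}\nu(B(x,r))<+\infty$. Since $s<d-2$, the integral $R\nu$ then converges absolutely everywhere, and
defines a continuous function tending to $0$ at infinity. Since $K$ is odd,
\begin{equation}\label{cancel}
\int R\nu\,d\nu=0\,.
\end{equation}

The following symbols recur in several sections.
\medskip

$\beta=\frac{s-1}2=\frac d2-\gamma$, so that $\beta\ge\frac52$;

$\on\nu=\max_{\supp\nu}|R\nu|$ and $\all\nu=\sup_{\R^d}|R\nu|$;

$S(Y)=Y_1+Y_2$ and $D(Y)=(d-1)Y_1-Y_2$ for $Y\in\R^2$;

$\sigma(Y)=D(Y)/S(Y)$ the slope of a vector $Y$ with $S(Y)>0$;

$\Sigma_a$, $\nu_a$, $x_a$ a shell, its measure, and its marked point;

$F_T$ the field of a shell on itself;

$W_T$ the field of the next shell, and $W$ its limit as $T\to\infty$;

$v$, $I$, $b_\pm$, $T$ parameters, chosen in this order;

$\Lambda=T/v$ the ratio of the sizes of consecutive shells.

\section{Why the exponent $2s/3$ matters}\label{plan}

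This section only explains the plan. Suppose that $\nu$ is an infinite measure, diffuse on bounded sets, such that $R\nu=0$ on $\supp\nu$ and
$\nu(B(0,r))\approx r^\kappa$ for large $r$, with $\kappa<s$. Cut it off at a large radius $r$. The transform of the resulting block is
$O(r^{\kappa-s})$ on its support, while a portion $p\approx r^{-\kappa}$ of its mass lies in the unit ball, where the $s$-density is about $1$.

Replacing all the mass of a measure by tiny copies of the block can be viewed as a trial, in which a point reaches
density $1$ with probability $p$. About $1/p$ trials are needed for most points to succeed. By \eqref{cancel}, the contributions of different trials
to the transform are almost orthogonal, so the square of the total is about $r^{2(\kappa-s)}/p=r^{3\kappa-2s}$.
If $\kappa<2s/3$, then density $1$ can be reached almost for free.

We shall construct such a measure, with $\kappa$ close to $\frac{s+1}2$, as a tower of shells. Each shell is held in
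equilibrium by the next one. This is possible because $K$ is very large near the light cone $H=0$, and changes direction there.

\section{The kernel near the light cone}\label{kernel}

The right hand side of \eqref{symbol} is positive because $0<\gamma-1\le1$. Differentiating
$t^{\gamma-1}(|\xi|^2+itH(\xi))^{1-\gamma}$ in $t$, we see that it equals
$$
\frac{\gamma-1}2\int_{-T}^T|t|^{\gamma-2}\bigl((1+it)|\xi'|^2+(1-it)\xi_d^2\bigr)^{-\gamma}\,dt\,.
$$
Write $A^{-\gamma}=\Gamma(\gamma)^{-1}\int_0^\infty\lambda^{\gamma-1}e^{-\lambda A}\,d\lambda$ and invert the Fourier
transforms of the Gaussians. For fixed $t$, the power in the last integrand is then the Fourier transform of a positive constant times
$$
(1+it)^{-\frac{d-1}2}(1-it)^{-\frac12}\Bigl(\frac{|x'|^2}{1+it}+\frac{x_d^2}{1-it}\Bigr)^{-\beta}
=w(t)\bigl(|x|^2-itH(x)\bigr)^{-\beta},
$$
where
$$
w(t)=(1+t^2)^{\frac{\beta-\gamma}2}\exp\Bigl(-i\,\frac{d-2}2\arctan t\Bigr).
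$$
Consequently,
\begin{equation}\label{Kformula}
K(x)=c_1\beta\int_{-T}^T|t|^{\gamma-2}w(t)\,
\frac{it\nabla H(x)-2x}{(|x|^2-itH(x))^{\beta+1}}\,dt\,.
\end{equation}
We need three properties of this kernel.

\prop{The size bound} For $T\ge1$,
\begin{equation}\label{size}
|K(x)|\le CT^\beta|x|^{-s}.
\end{equation}
Indeed, the integrand in \eqref{Kformula} is at most $C|t|^{\gamma-2}(1+|t|)^{\beta-\gamma+1}|x|^{-s}$ in absolute value.

\prop{The limit profile} Put $\vartheta=(d-2)\pi/4$ and
$$
g(q)=\re\,\bigl[\,ie^{-i\vartheta}(1-iq)^{-\beta}\bigr],\qquad q\in\R\,.
$$
If $T\to\infty$ and the point $z=z_T$ satisfies $|z|^2\to2$ and $TH(z)\to2q$, then
\begin{equation}\label{limit}
T^{-\beta}K(z)-c_2\,g(q)\nabla H(z)\to0\,,\qquad c_2=2^{-\beta}c_1\,.
\end{equation}
To see this, put $t=T\tau$ in \eqref{Kformula} and divide by $T^\beta$. The new integrand is dominated by $C|\tau|^{\gamma-2}$, and its values at
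$\pm\tau$ are complex conjugate. For $\tau>0$, it equals
$$
ie^{-i\vartheta}\tau^{\beta-1}(2-2i\tau q)^{-\beta-1}\nabla H(z)+o(1)\,.
$$
It remains to use $\int_0^1\tau^{\beta-1}(1-i\tau q)^{-\beta-1}\,d\tau=\beta^{-1}(1-iq)^{-\beta}$.

\prop{The sign pattern} There are two simple zeros $q_-<q_+$ of $g'$ such that
\begin{equation}\label{signs}
g'>0\ \text{ on }(q_-,q_+),\qquad g'''(q_-)<0<g'''(q_+)\,.
\end{equation}
Indeed, let $q=\tan\omega$ and $\chi=\vartheta-(\beta+1)\omega$. Then
$$
g'(q)=-\beta\cos^{\beta+1}\!\omega\,\cos\chi\,,\qquad
g'''(q)=\beta(\beta+1)(\beta+2)\cos^{\beta+3}\!\omega\,\cos(\chi-2\omega)\,.
$$
As $\omega$ goes from $0$ to $\pi/2$, the angle $\chi$ decreases from $\vartheta$ to $(d-3-s)\pi/4\le0$.
Since $d\ge9$, we have $\vartheta>3\pi/2$. Let $q_-$ and $q_+$ correspond to $\chi=3\pi/2$ and $\chi=\pi/2$. At these two points
$\cos(\chi-2\omega)$ equals $-\sin2\omega$ and $\sin2\omega$ respectively, and $\sin2\omega>0$.

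\section{A shell and its own field}\label{shell}

For $|a|\le T/2$, let
$$
\Sigma_a=\{x:\ |x'|^2=1+a/T,\ \ x_d^2=1-a/T\}\,.
$$
This \emph{shell} consists of two spheres of dimension $d-2$. On it, $|x|^2=2$ and $TH(x)=2a$. Let $\nu_a$ be the
uniform probability measure on $\Sigma_a$; it is diffuse. We mark the point
$$
x_a=\sqrt{1+a/T}\,e_1+\sqrt{1-a/T}\,e_d\in\Sigma_a\,.
$$

The group $O(d-1)\times O(1)$ preserves $G$ and $\nu_a$, and acts transitively on $\Sigma_a$. If a measure
is invariant under this group, then its transform at a point of the plane spanned by $e_1$ and $e_d$ lies in that plane,
which we identify with $\R^2$. Moreover, if the transform vanishes at a multiple of $x_a$, then it vanishes on the whole corresponding dilate of $\Sigma_a$.

Put $F_T(a)=R\nu_a(x_a)\in\R^2$. This is a continuous function of $a$.

\prop{Claim 1} {\it For $T\ge1$ and $|a|\le T/2$, we have
$|F_T(a)|\le C_1$ and $\langle x_a,F_T(a)\rangle\le-c_3$.}
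\medskip

Let $\theta$ be the angle between $\xi$ and $e_d$, and write $\widehat G(\xi)=|\xi|^{-2\gamma}k(\theta)$. Thus
$k(\theta)=T^{\gamma-1}\re\,(1-iT\cos2\theta)^{1-\gamma}$. We have
\begin{equation}\label{angular}
\int_0^\pi k(\theta)\,d\theta\le C,\qquad\int_0^\pi k(\theta)\sin^{d-2}\theta\,d\theta\ge c\,.
\end{equation}
For $\gamma=2$, this is clear from $k=T/(1+T^2\cos^22\theta)$. For $\gamma<2$, it follows from
$c\le k(\theta)\le|\cos2\theta|^{1-\gamma}$.

By symmetry, the two coordinates of $F_T(a)$ equal $\int\langle R\nu_a,n\rangle\,d\nu_a$, with
$n=(x'/|x'|,0)$ and $n=(0,\operatorname{sign}x_d)$ respectively. By the standard decay estimate for smooth densities on a sphere in $\R^{d-1}$,
the Fourier transforms of $\nu_a$ and $n\nu_a$ are at most
$C(1+|\xi'|)^{-(d-2)/2}$. So the Plancherel formula gives
$$
|F_T(a)|\le C\int\frac{|\xi|\,\widehat G(\xi)\,d\xi}{(1+|\xi'|)^{d-2}}
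\le C\int_0^\pi k(\theta)\,d\theta\int_0^\infty\rho^{d-2\gamma}\min(1,\rho^{2-d})\,d\rho\le C_1\,.
$$
The integral in $\rho$ converges because $\gamma>\frac32$. (To justify the use of the Plancherel formula, mollify $\nu_a$ and pass to the limit.)

For any diffuse $\nu$, symmetrization and Euler's identity yield
\begin{equation}\label{virial}
\int\langle x,R\nu(x)\rangle\,d\nu(x)=-\beta\iint G(x-y)\,d\nu(x)\,d\nu(y)=-c\int\widehat G\,|\widehat\nu|^2\,d\xi\,.
\end{equation}
For $\nu=\nu_a$, the left hand side is $\langle x_a,F_T(a)\rangle$. Since $|\widehat\nu_a|\ge c$ for $|\xi|\le\frac12$,
the second bound in \eqref{angular} finishes the proof of the claim.

We now introduce the compact set
$$
\Y=\{Y\in\R^2:\ |Y|\le C_1+1,\ \ S(Y)\ge c_3/2\}
$$
and put $C_2=\max_\Y|\sigma|$. If $a$ stays bounded and $T\to\infty$, then $x_a\to(1,1)$. So, for large $T$,
Claim 1 places $-F_T(a)$, together with a neighborhood of fixed size, inside $\Y$.

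\section{Steering with a distant shell}\label{steer}

Fix $v>0$, let $\Lambda=T/v$, and define
$$
W_T(a',a)=T^{-\beta}R\nu_a(x_{a'}/\Lambda)\in\R^2.
$$
Let $\zeta$ be uniformly distributed on the unit sphere of $\R^{d-1}$, let $\zeta_1$ be its first coordinate, and let $\epsilon=\pm1$ be an
independent random sign. The point $y=(-\sqrt{1+a/T}\,\zeta,\sqrt{1-a/T}\,\epsilon)$ has distribution $\nu_a$. For
$z=x_{a'}/\Lambda-y$, with $a$ and $a'$ bounded and $T\to\infty$, we have
$$
|z|^2\to2,\qquad TH(z)=2\bigl(a+v\zeta_1+v\epsilon\bigr)+o(1),\qquad\nabla H(z)\to2(\zeta,\epsilon)\,.
$$
Hence \eqref{limit} shows that, uniformly for bounded $a$ and $a'$,
\begin{equation}\label{Wlimit}
W_T(a',a)\to W(a)=2c_2\,\mathbb E\,\bigl[\,g(a+v\zeta_1+v\epsilon)\,(\zeta_1,\epsilon)\bigr]\,.
\end{equation}
The next claim says that, by varying $a$, we can make this vector point in any direction that occurs in $\Y$.

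\prop{Claim 2} {\it There are $v>0$ and an interval $I=[a_-,a_+]$ such that $S(W)>0$ on $I$ and
$$
\sigma(W(a_-))<-C_2,\qquad\sigma(W(a_+))>C_2\,.
$$}

We have $\mathbb E\zeta_1^2=\frac1{d-1}$ and $\mathbb E\zeta_1^4=\frac3{d^2-1}$. Taylor's formula gives
\begin{align*}
\frac{(d-1)W_1(a)}{2c_2}&=vg'(a)+\frac{v^3}6\Bigl(3+\frac3{d+1}\Bigr)g'''(a)+O(v^5)\,,\\
\frac{W_2(a)}{2c_2}&=vg'(a)+\frac{v^3}6\Bigl(1+\frac3{d-1}\Bigr)g'''(a)+O(v^5)\,.
\end{align*}
So, as $v\to0$, the functions $S(W)/v$ and $D(W)/v^3$ converge locally uniformly to positive multiples of $g'$ and
$g'''$ respectively.

Consider the component of the set $\{a:S(W(a))>0\}$ containing $\frac12(q_-+q_+)$. By \eqref{signs}, for small $v$
this is a bounded interval whose endpoints are close to $q_-$ and $q_+$. At both endpoints $S(W)=0$, while $D(W)$ is negative at the left one and positive at the right one.
Thus $\sigma(W)$ tends to $-\infty$ at the left endpoint and to $+\infty$ at the right one.
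A sufficiently large closed subinterval serves as $I$.

We fix such $v$ and $I$. We also fix $0<b_-<b_+$ so that
\begin{equation}\label{brange}
b_-<\frac{S(Y)}{S(W(a))}<b_+\qquad\text{for all }Y\in\Y,\ a\in I\,.
\end{equation}
By \eqref{Wlimit}, for large $T$, both Claim 2 and \eqref{brange} remain true with $W_T(a',\cdot)$ in place of $W$, for every $a'\in I$.

\section{The tower of shells}\label{tower}

Put $M=\Lambda^sT^{-\beta}=v^{-s}T^{\beta+1}$. We take $T$ so large that $I\subset[-T/2,T/2]$, $\Lambda\ge2$, and
\begin{equation}\label{ratios}
Mb_-\ge2,\qquad Mb_+\Lambda^{-s}\le\tfrac12,\qquad(Mb_+)^3\Lambda^{-2s}\le\tfrac12\,.
\end{equation}
This is possible because the last two quantities equal $b_+T^{-\beta}$ and $b_+^3v^{-s}T^{1-\beta}$, and $\beta>1$.

Let $X$ be the set of all sequences $(a_j,b_j)_{j\ge1}$ with $a_j\in I$ and $b_j\in[b_-,b_+]$. It is convex, and compact in the product
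topology. Given a point of $X$, put $a_0=a_-$, $m_0=1$, and $m_{j+1}=Mb_{j+1}m_j$. Let $\nu^j$ be the uniform probability measure on
$\Lambda^j\Sigma_{a_j}$, and let
$$
\nu=\sum_{j\ge0}m_j\nu^j.
$$
Since $\all{\nu^j}\le C\,T^\beta\Lambda^{-js}$, the series for $R\nu$ converges uniformly by \eqref{ratios}.

\prop{Claim 3} {\it If $T$ is large enough, then $R\nu=0$ on $\supp\nu$ for some point of $X$.}
\medskip

By homogeneity,
\begin{equation}\label{balance}
m_j^{-1}\Lambda^{js}\,R\nu(\Lambda^jx_{a_j})=F_T(a_j)+b_{j+1}W_T(a_j,a_{j+1})+Z_j\,,
\end{equation}
where $Z_j$ is the contribution of the shells with numbers other than $j$ and $j+1$. The distance between the $i$-th and the $j$-th shell is at least
$\frac12\Lambda^{\max(i,j)}$ for $i\ne j$. So \eqref{size} and \eqref{ratios} give
$$
|Z_j|\le CT^\beta\Bigl[\sum_{n\ge1}(Mb_-)^{-n}+\sum_{n\ge2}(b_+T^{-\beta})^n\Bigr]
\le C\Bigl[\frac{v^s}{b_-T}+\frac{b_+^2}{T^{\beta}}\Bigr].
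$$
This tends to $0$ as $T\to\infty$, uniformly in $j$ and on $X$. Therefore, for large $T$,
$$
Y_j=-F_T(a_j)-Z_j\in\Y\qquad\text{for all }j\ge0\,.
$$
Also, $Y_j$ is a continuous function on $X$, being the sum of a uniformly convergent series of continuous functions.

Write $V_j=W_T(a_j,a_{j+1})$, and let $\pi_I$ be the nearest point projection of $\R$ onto $I$. By \eqref{brange}, the rule
$$
a_{j+1}\mapsto\pi_I\bigl(a_{j+1}-\sigma(V_j)+\sigma(Y_j)\bigr),\qquad
b_{j+1}\mapsto\frac{S(Y_j)}{S(V_j)}\qquad(j\ge0)
$$
defines a continuous map of $X$ into itself. It has a fixed point by the Schauder--Tychonoff theorem.

At the fixed point, $a_{j+1}\ne a_-$. Otherwise we would have $\sigma(V_j)<-C_2\le\sigma(Y_j)$, and the map would move $a_{j+1}$ to the right.
Likewise, $a_{j+1}\ne a_+$. Thus $a_{j+1}$ is an interior point of $I$, which forces $\sigma(V_j)=\sigma(Y_j)$. Together with
$b_{j+1}S(V_j)=S(Y_j)$, this means that $b_{j+1}V_j=Y_j$, because the forms $S$ and $D$ are linearly independent. So \eqref{balance} vanishes for
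every $j$, and the claim follows by symmetry.

From now on, $T$ and the measure $\nu$ of Claim 3 are fixed.

\section{The building block}\label{block}

\prop{Claim 4} {\it There is $C_3\ge1$ with the following property. For every $\e>0$, there are a diffuse probability measure $\tau$,
a number $p\in(0,1)$, and a closed ball $B$ of radius $\rho$ such that
$$
\tau(B)\ge p,\qquad\rho^s\le C_3\,p,\qquad\all\tau\le C_3,\qquad\on\tau^2\le\e p\,.
$$}

Take $J\ge1$ and let $\nu'=\sum_{j\le J}m_j\nu^j$. Denote its total mass by $1/p$, so that $1/p\le2m_J$. By \eqref{ratios},
$$
\all{\nu'}\le C\sum_{j\ge0}m_j\Lambda^{-js}\le C\,.
$$
On $\supp\nu'$, Claim 3 gives $R\nu'=-\sum_{j>J}m_jR\nu^j$, whence
$$
\on{\nu'}\le C\sum_{j>J}m_j\Lambda^{-js}\le Cm_J\Lambda^{-Js}.
$$
By the last inequality in \eqref{ratios},
$$
\on{\nu'}^2/p\le Cm_J^3\Lambda^{-2Js}\le C2^{-J},
$$
which is less than $\e$ for large $J$. Let $\tau$ be the image of $p\nu'$ under the map $x\mapsto p^{1/s}x$. This normalization changes neither
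$\on\cdot$ nor $\all\cdot$. The image of the zeroth shell carries mass $p$ and lies in the ball $B$ of radius $\sqrt2\,p^{1/s}$ centered at the origin. The claim is proved.

We shall also use a trivial block. For $t>0$, let $\lambda_t$ be the normalized Lebesgue measure on $B(0,t^{-1/s})$. It is diffuse, and
$\all{\lambda_t}=C_4t$.

\section{The replacement procedure}\label{replace}

Let $\mu$ be a diffuse probability measure, and fix finitely many diffuse probability measures, to be called \emph{templates}.
Divide $\R^d$ into half-open cubes $Q$ with side $h$ and centers $c_Q$. To each cube with $\mu(Q)>0$, assign one of the templates, say $\tau$.
Let $\tau_Q$ be the image of $\mu(Q)\tau$ under the map
\begin{equation}\label{copy}
x\mapsto c_Q+\mu(Q)^{1/s}x\,.
\end{equation}
For the other cubes, put $\tau_Q=0$. The result of the replacement is the diffuse probability measure $\mu'=\sum_Q\tau_Q$.

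The copy $\tau_Q$ has the same values of $\on\cdot$ and $\all\cdot$ as its template. Also,
$\mu(Q)^{1/s}=O(h^{(d-2)/s})=o(h)$. So, for small $h$, the map \eqref{copy} sends any fixed bounded set, and in particular the support of the template, into
$B(c_Q,h/8)$.

Let $\delta>0$. We assert that the following three properties hold for all small $h$, however the templates are assigned.

\prop{Additivity} On every cube $Q$, the function $R\mu$ oscillates by at most $\delta$, and
\begin{equation}\label{add}
|R\mu'-R\mu-R\tau_Q|\le\delta\,.
\end{equation}
The first statement is just the uniform continuity of $R\mu$. For the second, fix $x\in Q$. The cubes $Q'$ with $|x-c_{Q'}|\le2\sqrt d\,h$
have total mass $O(h^{d-2})$, and for $Q'\ne Q$ the support of $\tau_{Q'}$ is at distance at least $h/4$ from $x$. So these cubes
contribute $O(h^{d-2-s})$ to both $R\mu(x)$ and $R\mu'(x)-R\tau_Q(x)$. On each remaining cube, the measures $\mu$ and $\mu'$ have equal masses.
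By the smoothness of $K$, the total contribution of these cubes to $R\mu'(x)-R\mu(x)$ is at most
$$
Ch\int_{|x-y|>h}\frac{d\mu(y)}{|x-y|^{s+1}}=O\bigl(h^{d-2-s}\log\tfrac1h\bigr)\,.
$$
Both errors tend to $0$ uniformly in $x$.

\prop{The global bound} We have
\begin{equation}\label{global}
\all{\mu'}\le\max\bigl(\all\mu,\ \on\mu+\max_Q\all{\tau_Q}+\delta\bigr)+\delta\,.
\end{equation}
This follows from \eqref{add}, since a cube with $\tau_Q\ne0$ meets $\supp\mu$.

\prop{Almost orthogonality} We have
\begin{equation}\label{orth}
\int|R\mu'|^2\,d\mu'\le\int|R\mu|^2\,d\mu+\max_Q\on{\tau_Q}^2+\delta\,.
\end{equation}
Indeed, $R\mu'=R\mu(c_Q)+R\tau_Q+o(1)$ on $Q$ as $h\to0$, and $\int R\tau_Q\,d\tau_Q=0$ by \eqref{cancel}. So the left hand side equals
$$
\sum_Q|R\mu(c_Q)|^2\mu(Q)+\sum_Q\int|R\tau_Q|^2\,d\tau_Q+o(1)\,.
$$

\section{Repeated trials}\label{trials}

\prop{Claim 5} {\it There is $C_5$ with the following property. For every $\eta\in(0,\frac12]$, there is a diffuse probability measure
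$\omega$ such that
$$
\on\omega\le C_5\eta,\qquad\all\omega\le C_5,
$$
and $\supp\omega$ is covered by finitely many closed balls whose radii satisfy $\sum r_i^s\le C_5$.}
\medskip

Choose $\e>0$ so small that $\e\le\eta^2/4$ and $12\e(1+\log\frac1\eta)\le\eta^3$. Take $\tau$, $p$, $B$ from Claim 4, and put
$$
\alpha=\sqrt{\e p}\le\eta/2,\qquad N=\bigl\lceil p^{-1}\log\tfrac1\eta\bigr\rceil,\qquad\delta=\min(\alpha^2,\alpha/N)\,.
$$
Fix $t$ with $\all{\lambda_t}\le\delta$. We construct measures $\mu_n$ and compact sets $A_n$, $0\le n\le N$, starting with
$\mu_0=\lambda_t$ and $A_0=\varnothing$.

Given $\mu_n$ and $A_n$, take a small mesh $h_n$. Call a cube $Q$ with $\mu_n(Q)>0$ \emph{active} if
$$
Q\cap A_n=\varnothing\quad\text{and}\quad|R\mu_n(c_Q)|\le\eta\,.
$$
To get $\mu_{n+1}$, use the template $\tau$ in the active cubes and $\lambda_t$ in all the others. For an active $Q$, let $B_Q$ be the image of $B$ under \eqref{copy}.
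Let $A_{n+1}$ be the union of these balls and the closed $\sqrt d\,h_n$-neighborhood of $A_n$.
We require that the conclusions of Section \ref{replace} hold with the above $\delta$, and that $\sqrt d\,h_n$ be at most $2^{-n}$ times the radius of each ball
$B_Q$ created at an earlier step.

\prop{Step 1: the transform stays small} By \eqref{add}, on $\supp\mu_{n+1}$ the function $|R\mu_{n+1}|$ is at most $\eta+\alpha+2\delta$ in the
active cubes, and at most $\on{\mu_n}+3\delta$ in the others. Hence
$$
\on{\mu_n}\le\eta+\alpha+2\delta+3N\delta\le4\eta\qquad(0\le n\le N)\,.
$$
Since $N\delta\le1$, inequality \eqref{global} now gives $\all{\mu_n}\le C$.

\prop{Step 2: few cubes are stopped} By \eqref{orth}, $\int|R\mu_n|^2\,d\mu_n\le3N\alpha^2$. If $|R\mu_n(c_Q)|>\eta$, then
$|R\mu_n|\ge\eta/2$ on $Q$. So the total $\mu_n$-mass of such cubes is at most
$$
12N\alpha^2\eta^{-2}\le12\e\bigl(1+\log\tfrac1\eta\bigr)\eta^{-2}\le\eta\,.
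$$

\prop{Step 3: most of the mass gets covered} Put $u_n=\mu_n(\R^d\setminus A_n)$. Let $u'_n\le u_n$ be the total mass of the cubes disjoint from $A_n$,
and let $u''_n$ be that of the active cubes. By Step 2, $u''_n\ge u'_n-\eta$. Every cube meeting $A_n$ lies in $A_{n+1}$, and in
each active cube at least the portion $p$ of the new mass lies in $A_{n+1}$. Thus $u_{n+1}\le u'_n-pu''_n$, which implies that
$$
u_{n+1}\le(1-p)u_n+p\eta\qquad\text{and}\qquad pu''_n\le u_n-u_{n+1}\,.
$$
The first inequality gives $u_N\le(1-p)^N+\eta\le2\eta$. The second shows that the sum of the $s$-th powers of the radii of all balls $B_Q$, over all steps,
is at most
$$
\sum_n\rho^su''_n\le C_3\sum_n(u_n-u_{n+1})\le C_3\,.
$$

\prop{Step 4: covering the rest} Make one more replacement, with a mesh $h_N$ subject to the same requirements, using the template $\lambda_\eta$ in every
cube. Call the result $\omega$. By \eqref{add}, \eqref{global} and Step 1, we have $\on\omega\le C\eta$ and $\all\omega\le C$.
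By the choice of the meshes, the cubes meeting $A_N$ are covered by the doubled balls $2B_Q$. The copy in any other cube $Q$ is supported on a ball of radius
$(\mu_N(Q)/\eta)^{1/s}$, and the $s$-th powers of these radii add up to at most $u_N/\eta\le2$. Claim 5 follows.

\section{The limit measure}\label{limitm}

Let $\omega_j$ be the measure of Claim 5 with $\eta=2^{-j}$. Start with $\mu^{(0)}=\lambda_1$. Obtain $\mu^{(j)}$ from
$\mu^{(j-1)}$ by a replacement with $\delta=2^{-j}$ and a small mesh $h_j$, using the template $\omega_j$ in every cube.

The cover of $\supp\omega_j$ is carried by \eqref{copy} to a cover of the copy in $Q$, with
$\sum r_i^s\le C_5\,\mu^{(j-1)}(Q)$. We refer to all these balls, and to the cubes of positive mass, as those of stage $j$.
We choose $h_j$ so small that, in addition,
\begin{itemize}
\item[(a)] the balls belonging to $Q$ lie in $B(c_Q,h_j/8)$;
\item[(b)] $\mu^{(j-1)}(Q)\le2^{-j}h_j^s$ for every $Q$;
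\item[(c)] for $j\ge2$, the number $\sqrt d\,h_j$ is at most half the least radius of a ball of stage $j-1$.
\end{itemize}
Condition (b) can be met because $\mu^{(j-1)}$ is diffuse and $s<d-2$.

The $i$-th replacement moves mass by at most $\sqrt d\,h_i$. So the measures $\mu^{(j)}$ converge weakly to a probability measure $\mu$ with compact
support $E$. By (a) and (c), the mass of the copy in a cube $Q$ of stage $j$ stays forever in the doubled balls belonging to $Q$, and hence in
$B(c_Q,h_j/4)$. In particular, $\mu^{(i)}(Q)=\mu(Q)$ for all $i\ge j-1$, and each cube of a later stage is contained in a cube of stage $j$.

\prop{Boundedness} By \eqref{add}, $\on{\mu^{(j)}}\le\on{\mu^{(j-1)}}+C2^{-j}$, so these quantities are bounded. Then \eqref{global} gives
$\all{\mu^{(j)}}\le C$ for all $j$. Since $R\mu^{(j)}\to R\mu$ in the sense of distributions, $R\mu\in L^\infty(\R^d)$.

\prop{Finite measure and lower irregularity} Let $Q$ be a cube of stage $j$. For each $i>j$, the set $E\cap Q$ is covered by the doubled balls of stage $i$ belonging to
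the cubes contained in $Q$. Letting $i\to\infty$, we get
$$
\HH^s(E\cap Q)\le C\mu(Q)\le C2^{-j}h_j^s\,.
$$
Summing the first inequality over $Q$ gives $\HH^s(E)\le C$. If $x\in E\cap Q$, then $B(x,h_j/5)\subset Q$. Hence both $\mu$ and $\HH^s|_E$ have lower $s$-density zero at
every point.

\prop{Positive measure} Here we repeat the proof of the growth bound in \cite{ENV}. Take a nonnegative $\f\in C_0^\infty(\R^d)$ that is at least $1$ on
the unit ball, and define a vector field $\psi$ by
$$
\widehat\psi(\xi)=-\frac{i\xi}{|\xi|^2\,\widehat G(\xi)}\,\widehat\f(\xi)\,.
$$
The multiplier is smooth away from the origin and homogeneous of positive degree $2\gamma-1$, so $\psi\in L^1\cap L^\infty$. Also, $\sum_lK_l*\psi_l=\f$. By scaling,
\begin{equation}\label{growth}
\mu(B(c,r))\le\int\f\bigl(\tfrac{\cdot-c}r\bigr)\,d\mu
=-r^{s-d}\int\bigl\langle R\mu,\psi\bigl(\tfrac{\cdot-c}r\bigr)\bigr\rangle\,dx\le Cr^s\|R\mu\|_{L^\infty}\,.
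\end{equation}
It follows that $\HH^s(E)>0$. The proof of the theorem is complete.

\section{Concluding remarks}

The maximum principle fails for the kernel $K$, even for positive measures and even with a large constant. Indeed, the blocks of Claim 4 have
$\on\tau\to0$ as $\e\to0$, while \eqref{growth}, applied to $\tau$ and $B$, gives $\all\tau\ge c$. Since $R\tau$ is uniformly continuous, the same is true after a slight
mollification. Thus the analog of Conjecture 1.1 of \cite{EN} is false for elliptic Riesz kernels.

The Wolff potential does not govern these kernels either. Since $\HH^s(E)<+\infty$, the measure $\mu$ has positive upper $s$-density $\mu$-almost
everywhere, and so
$$
\int_0^1\Bigl(\frac{\mu(B(x,r))}{r^s}\Bigr)^2\,\frac{dr}r=+\infty\qquad\text{for $\mu$-a.e. }x\,.
$$
For non-integer $s$, this shows that the description in \cite{JNRT} has no counterpart for general elliptic Riesz kernels.

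Sections \ref{replace}--\ref{limitm} apply to any elliptic Riesz kernel with $s<d-2$ for which Claim 4 holds. Hence any proof of unboundedness for
$x/|x|^{s+1}$ in this range has to exclude, in particular, the blocks of Claim 4.

The restriction $d\ge9$ comes from \eqref{signs}, and we do not claim that it is optimal. Our set is far from being Ahlfors regular. We do not know whether
the David--Semmes theorem holds for the gradient of the fundamental solution of $\Delta^2+T^2\Box^2$.

\end{document}
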